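# Global nonlinear stability of Minkowski space for the Einstein–wave–Klein–Gordon system in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(2+1)$-dimensional Minkowski space is stable for the Einstein equations coupled to massive and massless scalar fields. No symmetry and no compact support are assumed. The solutions are causally geodesically complete, and the massive fields decay at the linear rate. At late times the metric approaches a self-similar dust spacetime. For free massive fields, this limit is flat only if those fields vanish identically.

## 1. Introduction

### 1.1 Previous results

Motivated by general relativity, Ifrim and Stingo [IS] proved almost global existence for quasilinear, strongly coupled wave–Klein–Gordon systems with null forms in two space dimensions. Global existence is known for several such models: see Stingo [St] for a $Q_0$ interaction, Zhang [Z] for compactly supported data, and Dong–Ma–Yuan [DMY] for semilinear systems.

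The system behind these models is the Einstein–Klein–Gordon system. In wave coordinates it is a quasilinear wave–Klein–Gordon system that violates the null condition. To my knowledge, the best results on it are the following.

* In $3+1$ dimensions, stability of Minkowski space is due to LeFloch–Ma [LM], Wang [W] and Ionescu–Pausader [IP].
* In $2+1$ dimensions, Huneau [H2] proved stability for a *massless* field with *compactly supported* data. Without compact support, she proved existence for an exponentially long time [H1].
* With a massive field in $2+1$ dimensions, Chen–Zhou [CZ] proved global regularity for a related system in *rotational symmetry*. They leave decay and completeness open.

We prove stability in $2+1$ dimensions with massive fields and without symmetry. The result is new for a single Klein–Gordon field, even with compactly supported data. For massless fields, it removes the compact support assumption of [H2].

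### 1.2 The theorem

Let $\phi=(u,v)\in\mathbb R^{n_0}\times\mathbb R^{n_1}$, where either factor may be absent. The target carries a smooth Riemannian metric
$$\langle\cdot,\cdot\rangle=\mathsf G_{ab}(u,v)\,du^adu^b+|dv|^2,$$
with Christoffel symbols $\Gamma$. The potential is smooth, with
$$V(v)=\tfrac12|mv|^2+O(|v|^3),\qquad m=\operatorname{diag}(m_j),\quad m_j>0.$$
We assume
$$\partial_j\partial_k\partial_lV(0)=0\quad\text{whenever } m_j=m_k+m_l. \tag{1.1}$$
This is automatic if $V$ is quadratic or $n_1=1$. The equations are
$$\operatorname{Ein}(g)=T:=\langle d\phi\otimes d\phi\rangle-\big(\tfrac12\langle\partial^\alpha\phi,\partial_\alpha\phi\rangle+V\big)g,\qquad \Box_g\phi=F, \tag{1.2}$$
where $\operatorname{Ein}$ is the Einstein tensor, and the $u$- and $v$-components of $F$ are
$$F^a=-\Gamma^a_{BC}\,g^{-1}(d\phi^B,d\phi^C),\qquad F^j=\partial_jV+\tfrac12\partial_{v^j}\mathsf G_{ab}\,g^{-1}(du^a,du^b).$$
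Every term of $F^a$ contains a factor $du$.

Initial data $(\gamma_0,k_0,\phi_0,\phi_1)$ on $\Sigma_0=\mathbb R^2$ are smooth and satisfy the constraint equations. In two dimensions, matter makes the metric conical at infinity, so $\gamma_0$ does not tend to the Euclidean metric $\gamma_E$. We assume that, for $|\alpha|\le10$,
$$
\begin{aligned}
|\partial^\alpha(\gamma_0-\gamma_E)|+\langle x\rangle|\partial^\alpha k_0|&\le\epsilon\langle x\rangle^{-|\alpha|},\\
|\partial^\alpha(x^i(\gamma_0-\gamma_E)_{ij})|+\langle x\rangle|\partial^\alpha(x^ik_{0,ij})|&\le\epsilon\langle x\rangle^{1-\nu-|\alpha|},\\
|\partial^\alpha(\phi_0,\phi_1)|&\le\epsilon\langle x\rangle^{-M}.
\end{aligned}\tag{1.3}
$$
Thus only the radial components of $\gamma_0-\gamma_E$ have to decay. The data of [H2] have this form, and §5.3 constructs data with massive fields.

Let $(\mathbb H,h_*)$ be the hyperbolic plane, with polar coordinates $(\rho,\theta)$.

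**Theorem 1.** *Fix the matter model, $\nu>0$ and $0<\delta\le1/20$. There are $a\in(0,1]$ and $M,\epsilon_0>0$ such that the following holds for data satisfying (1.3) with $\epsilon\le\epsilon_0$.*

**(a)** *The maximal Cauchy development is future and past causally geodesically complete.*

**(b)** *There is a Cauchy surface $\Sigma\cong\mathbb H$ to the future of $\Sigma_0$. Between the two surfaces there are coordinates in which $g$ is $O(\epsilon)$-close to the Minkowski metric $\eta$ and $|\phi|+|\partial\phi|\lesssim\epsilon\langle x\rangle^{-10}$.*

*The future of $\Sigma$ is $[0,\infty)\times\mathbb H$, with $g=-d\tau^2+\gamma$ and $\gamma=(1+O(\epsilon))\gamma^{\rm flat}$. Here $-d\tau^2+\gamma^{\rm flat}$ is the Minkowski metric in the coordinates of §3.1. Put*
$$R=\cosh^{1+a}\rho,\qquad s=\tau+R,\qquad \xi=R/s.$$
*In the norms of $d\tau^2+\gamma$,*
$$|v|+|\nabla v|\lesssim\epsilon s^{-1},\qquad |u|+s|\nabla u|\lesssim\epsilon s^{-1/2+2\delta},\qquad|\mathrm{Riem}|\lesssim\epsilon^2s^{-2}.$$

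**(c)** *There are $C^1$ functions $\psi_j:\mathbb H\to\mathbb C$ and a $C^2$ metric $h_\infty=h_*+O(\epsilon)$ such that*
$$sv^j=\operatorname{Re}(\psi_je^{im_j\tau})+O\big(\epsilon\xi+\epsilon s^{-1+4\delta}\big),\qquad \tau^{-2}\gamma\to h_\infty\ \text{ in }C^2_{\rm loc}. \tag{1.4}$$
*The Gauss curvature of $h_\infty$ is*
$$K(h_\infty)=-1+\tfrac12\sum_jm_j^2|\psi_j|^2. \tag{1.5}$$

**(d)** *If $V$ is quadratic and $\mathsf G$ does not depend on $v$, then all $\psi_j$ vanish identically if and only if $v\equiv0$.*

The limit $-d\tau^2+\tau^2h_\infty$ solves the Einstein equations with dust of density $(K(h_\infty)+1)\tau^{-2}$, by (2.1) below. In case (d), a nonzero massive field therefore makes the limit non-flat, and the rates for $v$ and the curvature are sharp.

The case $n_1=0$ with target the hyperbolic plane is the reduced form of the $3+1$ vacuum equations with a translational Killing field.

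We have not optimized $M$ or the decay rate of $u$. For compactly supported massless fields, [H2] gives a better rate. Masses that depend on $u$, as in [CZ], are not covered.

### 1.3 Method

We use geodesic normal coordinates throughout. The proof rests on three facts.

1. In $2+1$ dimensions, the Einstein equations in this gauge are ODEs for the metric, and the coupled system is symmetric hyperbolic.
2. Only the spatial stress drives these ODEs. The leading stress of a massive field oscillates, so it can be integrated by parts.
3. One can start from a convex surface with $r-t\sim r^{a/(2+a)}$. For small $a$, a ghost weight lets us treat it like a hyperboloid. For $a>0$, it is a Cauchy surface that stays away from the radiation zone, so crude estimates reach it.

Several ingredients come from earlier work. These are Klainerman's ODE argument [K], Alinhac's ghost weight [A], Shatah's normal forms [Sh], twisted derivatives [Wa], and the description of $2+1$ gravity by a Poincaré connection [Wi]. A geodesic foliation is used in [W]. Expanding $2+1$ spacetimes with closed slices are studied in [CM, F].

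## 2. The equations in geodesic gauge

Let $g=-dt^2+\gamma$ and $k=\frac12\partial_t\gamma$. We also view $k$ as an endomorphism, using $\gamma$, and define the endomorphism $\mathcal R=-(\partial_tk+k^2)$. The Gauss–Codazzi equations and the Cayley–Hamilton theorem give
$$\operatorname{Ein}_{00}=K(\gamma)+\det k,\quad \operatorname{Ein}_{0i}=(\operatorname{div}_\gamma k-d\operatorname{tr}k)_i,\quad \operatorname{Ein}^i_j=(\operatorname{tr}\mathcal R)\delta^i_j-\mathcal R^i_j. \tag{2.1}$$
The map $S\mapsto(\operatorname{tr}S)I-S$ is an involution on $2\times2$ matrices. So the spatial Einstein equations are equivalent to
$$\mathcal R=\big(\tfrac12|\partial_t\phi|^2+\tfrac12|d\phi|_\gamma^2-V\big)I-\gamma^{-1}\langle d\phi\otimes d\phi\rangle. \tag{2.2}$$
Here and below, $d\phi$ is the spatial differential.

Fix a time-independent reference metric, with divergence $\operatorname{div}$. Let $\mu_\gamma$ be the area density of $\gamma$ relative to it, and put $A=\mu_\gamma\gamma^{-1}$. The tensor $A$ is conformally invariant. With $p=\partial_t\phi$ and $q=A\,d\phi$, we obtain
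$$
\begin{aligned}
&\partial_t\gamma=2\gamma k,\qquad\partial_tk=-k^2-\mathcal R,\qquad\partial_t\phi=p,\\
&\partial_tp=\mu_\gamma^{-1}\operatorname{div}q-(\operatorname{tr}k)p-F,\qquad\partial_tq=A\,dp+(\operatorname{tr}k-2k)q.
\end{aligned}\tag{2.3}
$$
Both $\mathcal R$, given by (2.2), and $F$ are functions of the undifferentiated unknowns. Multiplying the last two equations by $\mu_\gamma$ and $A^{-1}$ makes the system symmetric hyperbolic.

We use the standard theory of such systems [T, Ch. 16]. Smooth, compactly supported perturbations of a smooth solution exist locally and are unique. They propagate no faster than the characteristic speed, here the speed of light. They continue as long as they remain bounded in $C^1$, with values in a compact set where the system is hyperbolic.

For any $(\gamma_0,k_0)$, the system has the explicit solution
$$\phi=0,\qquad\bar\gamma=\gamma_0\big((I+tk_0)\cdot,(I+tk_0)\cdot\big),\qquad\bar k=k_0(I+tk_0)^{-1}, \tag{2.4}$$
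as long as $I+tk_0$ is invertible. We will perturb around it.

The identity $q=A\,d\phi$ propagates by an ODE, and we always impose it initially.

**Lemma 2.** *A solution of (2.3) whose data satisfy the constraints solves (1.2).*

*Proof.* The tensor $\mathcal C=\operatorname{Ein}-T$ is divergence free, and $\mathcal C_{ij}=0$. The spatial components of its divergence give $\partial_t(\mu_\gamma\mathcal C_{0i})=0$, so $\mathcal C_{0i}=0$. The time component then gives $\partial_t(\mu_\gamma\mathcal C_{00})=0$. ∎

The evolution estimates below do not use the constraints. We may therefore cut off the matter data, keeping $(\gamma_0,k_0)$ fixed, and prove bounds independent of the cutoff. Finite speed of propagation then removes the cutoff. This justifies all continuity arguments and integrations by parts.

## 3. The future of an expanding surface

### 3.1 The model surface

View $\mathbb H$ as the unit hyperboloid in Minkowski space. In this section, the connection $D$, the divergence, all integrals and all unlabelled norms refer to $h_*$.

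Let $\Sigma_*$ be the surface of revolution
$$t=\frac{\cosh^{2+a}\rho}{2+a},\qquad r=\int_0^\rho\cosh^{2+a}\rho'\,d\rho'.$$
Its unit normal at parameter $(\rho,\theta)$ is the point $(\rho,\theta)\in\mathbb H$. The differential of the parametrization is an endomorphism $B$ of $T\mathbb H$, with radial eigenvalue $R$ and angular eigenvalue $r/\sinh\rho\in[R/3,R]$.

The induced metric is $\gamma_*=h_*(B\cdot,B\cdot)$ and the second fundamental form is $B^{-1}$. In normal coordinates from $\Sigma_*$, the Minkowski metric has
$$\gamma^{\rm flat}=h_*\big((\tau+B)\cdot,(\tau+B)\cdot\big).$$

The tensors $d\log R$ and $B/R$ are bounded with all their covariant derivatives, uniformly in $a\in(0,1]$. For $B/R$ at large $\rho$, note that $f=r/(R\sinh\rho)$ solves $f'=(1-f)\coth\rho-(1+a)f\tanh\rho$.

The surface is a graph $t=\Theta(r)$, with $0\le\Theta'<1$ and $\langle r\rangle\lesssim\Theta\le r+\frac12$. For large $\rho$, with constants depending on $a$,
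$$r\approx e^{(2+a)\rho},\qquad r-\Theta\approx e^{a\rho}. \tag{3.1}$$

**Proposition 3.** *There is $a\in(0,1]$, depending on $\delta$ and the matter model, with the following property. Suppose $\epsilon$ is small and smooth data $(\gamma_1,k_1,\phi,\partial_\tau\phi)$ on $\mathbb H$ satisfy*
$$\|R^{-2}(\gamma_1-\gamma_*)\|_{C^5}+\|R(k_1-B^{-1})\|_{C^5}+\|R^2\phi\|_{H^6}+\|R^2\partial_\tau\phi\|_{H^5}\le\epsilon. \tag{3.2}$$
*Then (2.3) has a smooth solution for all $\tau\ge0$. It has $k>0$, and it satisfies (1.4) and the estimates in Theorem 1(b) for $\gamma,u,v$.*

The rest of this section is the proof. **Until $a$ is chosen in §3.3, all constants are independent of $a$.**

### 3.2 Rescaled equations

Write $\dot f=s\partial_\tau f$, and set
$$h=s^{-2}\gamma,\qquad\kappa=sk-I,\qquad\mu=\mu_h.$$
Then $A=\mu h^{-1}$, and (2.3) becomes
$$
\begin{aligned}
&\dot h=2h\kappa,\qquad\dot\kappa=-\kappa-\kappa^2-s^2\mathcal R,\\
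&\ddot\phi+(1+\operatorname{tr}\kappa)\dot\phi=\mu^{-1}\operatorname{div}(A\,d\phi)-s^2F,\\
&(A\,d\phi)^{\cdot}=A(d\dot\phi-\dot\phi\,d\log s)+(\operatorname{tr}\kappa-2\kappa)A\,d\phi.
\end{aligned}\tag{3.3}
$$

Let $\bar h,\bar\kappa$ correspond to the solution (2.4) with data $(\gamma_1,k_1)$. With $S=(1-\xi)I+\xi(Rk_1)^{-1}$, we have
$$\bar\kappa=S^{-1}-I,\qquad\bar h=\gamma_1(k_1S\cdot,k_1S\cdot).$$
Hence $\bar h=s^{-2}\gamma^{\rm flat}+O(\epsilon)$, and $\bar h$ is uniformly equivalent to $h_*$. Put $\mathbf b=(\bar h-h_*,\bar\kappa,d\log s)$. Then
$$|D^j\mathbf b|\lesssim\xi+\epsilon\quad(0\le j\le5),\qquad|d\rho|_{\bar h}\le1+C\epsilon. \tag{3.4}$$
The last bound holds because the radial eigenvalue of $\tau+B$ is exactly $s$.

The differences $\tilde h=h-\bar h$ and $z=\kappa-\bar\kappa$ vanish initially and satisfy
$$\dot{\tilde h}=2\tilde h\bar\kappa+2hz,\qquad\dot z=-z-\bar\kappa z-z\bar\kappa-z^2-s^2\mathcal R. \tag{3.5}$$

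Let $\beta$ be the gradient of a Busemann function on $\mathbb H$. Thus $|\beta|=1$, $D\beta=h_*-\beta\otimes\beta$ and $\operatorname{div}\beta=1$. Define
$$
\begin{aligned}
U&=(U_0,U_1,U_2)=s^{1/2-2\delta}\big(u,\ \dot u+\tfrac12u,\ A\,du+\tfrac12u\beta\big),\\
W&=(W_0,W_1,W_2)=(sv,\ \dot v+v,\ A\,dv),
\end{aligned}
$$
and $X=(\tilde h,z,U,W)$.

We write $\simeq$ for equality modulo a term $\mathcal B(\mathbf b,X)X$, where $\mathcal B$ is smooth and $\mathcal B(0,0)=0$. We allow $\mathcal B$ to depend smoothly on $\beta$, $s^{-1}$ and $s^{-1/2+2\delta}$, which are bounded with all their derivatives. Then
$$
\begin{aligned}
&\dot{\tilde h}\simeq2z,&&\dot z\simeq-z,\\
&\dot U_0=U_1-2\delta U_0,&&\dot W_0=sW_1,\\
&\dot U_1\simeq\mu^{-1}\operatorname{div}U_2-\tfrac12\beta\cdot U_2-2\delta U_1,\qquad&&\dot W_1\simeq\mu^{-1}\operatorname{div}W_2-sm^2W_0,\\
&\dot U_2\simeq A\,dU_1+\tfrac12U_1\beta-2\delta U_2,&&\dot W_2\simeq A\,dW_1-W_2.
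\end{aligned}\tag{3.6}
$$
In the equations for $U$, the omitted terms have the form $\mathcal B(\mathbf b,X)U$.

To verify the linear terms, substitute into (3.3). For $Q=Du+\frac12u\beta$, the only identity needed is
$$\operatorname{div}Q-\tfrac12\beta\cdot Q=\Delta_{h_*}u+\tfrac14u.$$
For the nonlinear terms, use
$$s^2g^{\alpha\alpha'}\partial_\alpha f_1\partial_{\alpha'}f_2=-\dot f_1\dot f_2+h^{-1}(df_1,df_2).$$
The quantities $(\dot v,dv)$ and $s^{1/2-2\delta}(\dot u,du)$ are linear in $W$ and $U$ respectively. Hence $s^2\mathcal R$ and $s^2(F^j-m_j^2v^j)$ are at least quadratic in $X$. Since $F^a$ contains a derivative of $u$, the term $s^{5/2-2\delta}F^a$ has the form $\mathcal BU$.

We make the bootstrap assumption
$$|X|_1:=|X|+|DX|\le\sqrt\epsilon. \tag{3.7}$$
Initially $|X|_1\lesssim\epsilon$. We will prove that (3.7) implies this stronger bound, which gives global existence.

### 3.3 Energy estimates

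For a small constant $\sigma>0$, put
$$
\begin{aligned}
\mathbf e(X)={}&\sigma^2|\tilde h|^2+|z|^2+\sigma^2|U_0|^2+\mu\big(|U_1|^2+|W_1|^2+|mW_0|^2\big)\\
&+A^{-1}(U_2,U_2)+A^{-1}(W_2,W_2).
\end{aligned}
$$
Contracting derivative indices with $h_*$, define the total density and its flux:
$$\mathcal E=\sum_{j=0}^5\sigma^{2j}\mathbf e(D^jX),\qquad J^i=\sum_{j=0}^5\sigma^{2j}\big(D^jU_1\cdot D^jU_2^i+D^jW_1\cdot D^jW_2^i\big).$$
By Cauchy–Schwarz, every covector $\vartheta$ satisfies
$$2|\vartheta(J)|\le|\vartheta|_h\,\mathcal E. \tag{3.8}$$

We claim that
$$\dot{\mathcal E}\le2\operatorname{div}J+\big(C_*\sigma+C_\sigma(\xi+\sqrt\epsilon)\big)\mathcal E+\mathcal N, \tag{3.9}$$
where $C_*$ is independent of $\sigma$, and $\int_{\mathbb B}|\mathcal N|\le C_\sigma\sqrt\epsilon\int_{\mathbb B}\mathcal E$ on every unit ball $\mathbb B$.

To prove this, divide (3.6) by $s$, apply $D^j$, and multiply by $s$. The following list accounts for all the terms.

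* The mass terms commute exactly with this operation, and they cancel in $\dot{\mathcal E}$. The principal terms give $2\operatorname{div}J$. The damping terms $-z$, $-2\delta U$ and $-W_2$ have a good sign.

* The couplings $\dot{\tilde h}=2z$ and $\dot U_0=U_1$ contribute at most $C\sigma\mathcal E$, because of the factors $\sigma^2$ in $\mathbf e$.

* Curvature commutators and derivatives of $\beta$ occur only in the equations for $(U_1,U_2,W_1,W_2)$. They involve at most $j-1$ derivatives of these same variables, so they contribute at most $C\sigma\mathcal E$.

* The two terms with undifferentiated $\beta$ cancel when $h=h_*$. They leave $O(|h-h_*|)\mathcal E$. Time derivatives of $\mu$ and $A$ give $O(|\kappa|)\mathcal E$. Both are $O(\xi+\sqrt\epsilon)\mathcal E$.

* Split each coefficient $\mu^{-1}$, $A$, $\mathcal B$ into its value at $X=0$ and a remainder. By (3.4), the errors from the first parts, including those from derivatives of $s^{-1}$, are at most $C_\sigma(\xi+\epsilon)\mathcal E$.

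* The remainders give $\mathcal N$. Each remainder $f$ satisfies $\|f\|_{C^1}\lesssim\sqrt\epsilon$ and $\|f\|_{H^5(\mathbb B)}\lesssim\|X\|_{H^5(\mathbb B)}$. The required bound follows from (3.7) and the Moser estimates on $\mathbb B$ [T, Ch. 13]:
$$\|fX\|_{H^5}+\sum_{j\le5}\|[D^j,f]DX\|_{L^2}\lesssim\|f\|_{C^1}\|X\|_{H^5}+\|f\|_{H^5}\|X\|_{C^1}.$$

This proves (3.9).

The term $C_\sigma\xi$ is not small, and we absorb it with a ghost weight. We have $\dot\xi=-\xi$ and $d\xi=\xi(1-\xi)\,d\log R$. By (3.4), if $\sqrt\epsilon\ll a$ then
$$\dot\xi+|d\xi|_h\le-\xi+(1+2a)\xi(1-\xi)\le2a\xi-\xi^2. \tag{3.10}$$

Let $\mathsf w=s^{-2\delta}e^{\Lambda\xi}$. On each unit ball, $\mathsf w/s$ is comparable to a constant. Integrate (3.9) against $\mathsf w/s$, and use (3.8), (3.10) and $|d\log s|\lesssim\xi$. After enlarging $C_\sigma$, we get
$$\frac d{d\tau}\int\mathsf w\mathcal E\le\int\frac{\mathsf w}s\Big[-2\delta+C_*\sigma+(C_\sigma+2a\Lambda)\xi-\Lambda\xi^2+C_{\sigma,\Lambda}\sqrt\epsilon\Big]\mathcal E.$$
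Now choose, in this order,
$$\sigma\le\frac{\delta}{4C_*},\qquad\Lambda=\frac{(C_\sigma+1)^2}{\delta},\qquad a=\frac1{2\Lambda},$$
and then take $\epsilon$ small. The terms containing $\xi$ sum to at most $\delta/4$, so the bracket is negative. Since $1\le e^{\Lambda\xi}\le e^\Lambda$, we conclude that
$$\|s^{-\delta}X\|_{H^5}\lesssim\epsilon. \tag{3.11}$$

Repeat the computation for $U$ alone, with $j=0$ and weight $s^{2\delta}e^{\Lambda\xi}$. This is possible because its error terms are multiples of $U$. The weight contributes $+2\delta$ and the damping contributes $-4\delta$, so the bracket is again negative. Hence
$$\|s^\delta U\|_{L^2}\lesssim\epsilon. \tag{3.12}$$

### 3.4 Pointwise estimates

On unit balls, $H^5\subset C^3$ and $\|f\|_{C^1}\lesssim\|f\|_{L^2}^{1/2}\|f\|_{H^5}^{1/2}$. Since $W_2=A\,d(W_0/s)$, the bounds (3.11) and (3.12) give
$$|D^{\le3}X|\lesssim\epsilon s^\delta,\qquad|U|_1\lesssim\epsilon,\qquad|D^{\le2}W_2|\lesssim\epsilon s^{-1+2\delta}. \tag{3.13}$$

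We estimate the remaining variables along the lines where $(\rho,\theta)$ is fixed. On each such line,
$$\int_0^\infty\xi\,\frac{d\tau}s=1.$$
Write $O_1$ for a bound in $|\cdot|_1$, and let $\mathcal Q$ be the quadratic part of $\nabla V$. We have $W_1=\partial_\tau W_0$, and (3.3) and (3.13) give
$$\partial_\tau W_1+m^2W_0=-s^{-1}\mathcal Q(W_0)-s^{-1}(\operatorname{tr}\kappa)W_1+O_1(\epsilon s^{-2+4\delta}). \tag{3.14}$$
By (3.7), the whole right side is $O_1(\sqrt\epsilon\,s^{-1})$.

**The metric.** By (2.2), (3.13) and (3.14),
$$
\begin{aligned}
s^2\mathcal R&=\tfrac12\big(|W_1|^2-|mW_0|^2\big)I+O_1(\epsilon s^{-1+4\delta})\\
&=\tfrac12\partial_\tau(W_0\cdot W_1)I+O_1(\epsilon s^{-1+4\delta}).
\end{aligned}
$$
Put $\hat z=z+\frac1{2s}(W_0\cdot W_1)I$, so that $\hat z-z=O_1(\epsilon/s)$. The leading source in (3.5) cancels, and
$$s\partial_\tau|\hat z|_1\le(-1+C\xi+C\sqrt\epsilon)|\hat z|_1+C\epsilon s^{-1+4\delta}.$$
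Initially $|\hat z|_1\lesssim\epsilon/R$. Apply Gronwall's inequality, first here and then to the first equation of (3.5). This yields
$$|z|_1\lesssim\epsilon s^{-1+4\delta},\qquad|\tilde h|_1\lesssim\epsilon. \tag{3.15}$$

**The massive fields.** Put $c_j=e^{-im_j\tau}(W_1^j+im_jW_0^j)$. Then $\partial_\tau c_j$ equals $e^{-im_j\tau}$ times the $j$th component of (3.14).

The contribution of $\mathcal Q$ is a linear combination of terms
$$s^{-1}e^{i\Omega\tau}c_k^\pm c_l^\pm,\qquad\Omega=-m_j\pm m_k\pm m_l,$$
where $c^+=c$ and $c^-=\bar c$. By (1.1), only terms with $\Omega\ne0$ occur. Subtract from $c_j$ the same combination of the terms $(i\Omega s)^{-1}e^{i\Omega\tau}c_k^\pm c_l^\pm$, and call the result $\hat c_j$.

Using $\partial_\tau c=O_1(\sqrt\epsilon/s)$ and (3.15), we find
$$|\hat c-c|_1\lesssim\frac\epsilon s,\qquad|\partial_\tau\hat c|_1\lesssim\frac\xi s|\hat c|_1+\epsilon s^{-2+4\delta}. \tag{3.16}$$
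Gronwall's inequality gives $|W_0|_1+|W_1|_1\lesssim\epsilon$.

Thus $|X|_1\lesssim\epsilon$. The bootstrap closes, and the stated bounds on $\gamma,u,v$ follow. Also $k>0$, since $sk=S^{-1}+z$ has eigenvalues at least $1-C\epsilon$.

**Limits.** By (3.16), $c$ converges locally in $C^1$ to a limit $c^\infty$, with error $O(\epsilon\xi+\epsilon s^{-1+4\delta})$. Setting $\psi_j=c_j^\infty/(im_j)$ gives the first part of (1.4).

Interpolating between (3.13) and (3.15) gives $|D^{\le2}z|\lesssim\epsilon s^{-1/2+3\delta}$. By (3.5), $\tilde h$ then converges in $C^2_{\rm loc}$. Finally, $\bar h\to\gamma_1(k_1\cdot,k_1\cdot)=h_*+O(\epsilon)$ in $C^2_{\rm loc}$. This proves Proposition 3. ∎

## 4. From the initial surface to the expanding surface

Now $a$ is fixed, and we take $M\ge20$. We write $f=\mathcal O_n(\varpi)$ if $|\partial^\alpha f|\lesssim\varpi\langle x\rangle^{-|\alpha|}$ for $|\alpha|\le n$.

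Let $\bar g=-dt^2+\bar\gamma$ be the metric (2.4) for the data of Theorem 1. On $|t|\le4\langle x\rangle$,
$$\bar\gamma-\gamma_E=\mathcal O_{10}(\epsilon),\qquad\bar k=\mathcal O_{10}(\epsilon\langle x\rangle^{-1}).$$
Fix a smooth function $\chi_0$ of $t/\langle x\rangle$ that equals $1$ for $|t|\le3\langle x\rangle$ and $0$ for $|t|\ge4\langle x\rangle$.

### 4.1 The flat geometry at infinity

Let $Y(\theta)$ be a $2\pi$-periodic family of Killing fields of Minkowski space, that is, of elements of the Poincaré algebra. On a second copy of $\mathbb R^3$, with points $\mathbf x'=(t',x')$ and polar coordinates $(r',\theta')$, put
$$g_Y=\eta(\Xi,\Xi),\qquad\Xi=d\mathbf x'+\big(Y(\theta')\mathbf x'\big)\,d\theta'.$$

**Lemma 4.** *There are $Y$ with $\|Y\|_{C^9}\lesssim\epsilon^2$ and a smooth diffeomorphism $\Psi:(t,x)\mapsto\mathbf x'$ of $\mathbb R^3$ with the following properties. We have $\Psi=\mathrm{id}+\mathcal O_9(\epsilon\langle x\rangle)$, with $\Psi=\mathrm{id}$ for $r\le\frac12$, and*
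$$\bar g=\Psi^*g_Y+\mathcal O_8(\epsilon r^{-10})\qquad\text{for }r\ge2,\ |t|\le3\langle x\rangle.$$

*Proof.* Take the orthonormal coframe $(e^1,e^2)=\gamma_0^{1/2}dx$ and put $e^0=0$. Let $\omega^1{}_2$ be its connection form, and let $\omega^0{}_i=\omega^i{}_0=k_{0,ij}e^j$ in frame components.

Then $\omega=\mathcal O_9(\epsilon\langle x\rangle^{-1})$. For $r\ge1$, the radial component satisfies the better bound $\omega(\partial_r)=\mathcal O_9(\epsilon r^{-1-\nu})$. For $\omega^0{}_i$ this is part of (1.3). For $\omega^1{}_2$, note that (1.3) gives $\gamma_0=dr^2+f^2d\theta^2+\mathcal O_{10}(\epsilon r^{-\nu})$, and the corresponding coframe of $dr^2+f^2d\theta^2$ is parallel along rays.

Consider the Poincaré connection
$$\mathcal A=\begin{pmatrix}\omega&e\\0&0\end{pmatrix}.$$
Its torsion vanishes. The other components of its curvature $\mathcal F=d\mathcal A+\mathcal A\wedge\mathcal A$ are, up to sign, the first two expressions in (2.1). The constraints therefore give $\mathcal F=\mathcal O_9(\epsilon^2\langle x\rangle^{-30})$.

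Solve $\partial_r\mathsf P=\mathsf P\mathcal A(\partial_r)$ along rays, with $\mathsf P=I$ at the origin. Since $\omega(\partial_r)$ is integrable, for $r\ge1$ the Lorentz part of $\mathsf P$ is $I+\mathcal O_9(\epsilon)$, and its translation part is $(0,x)+\mathcal O_9(\epsilon r)$. In this radial gauge,
$$\mathsf P\mathcal A\mathsf P^{-1}-d\mathsf P\,\mathsf P^{-1}=Y_r(\theta)\,d\theta,\qquad Y_r=\int_0^r\mathsf P\,\mathcal F(\partial_r,\partial_\theta)\,\mathsf P^{-1}dr.$$
Hence $Y=\lim_{r\to\infty}Y_r$ exists, $\|Y\|_{C^9}\lesssim\epsilon^2$, and $Y_r-Y=\mathcal O_9(\epsilon^2r^{-20})$.

Solve $\mathsf H'=\mathsf HY$ for $\theta\in\mathbb R$, with $\mathsf H(0)=I$, and define
$$\Phi=\mathsf H(\theta)\mathsf P(r,\theta)\cdot(t,0,0),\qquad\Phi_0=\mathsf H(\theta')\cdot\mathbf x'.$$
Then $\Phi_0^*\eta=g_Y$. Moreover,
$$(\mathsf{HP})^{-1}d(\mathsf{HP})=\mathcal A+\mathsf P^{-1}(Y-Y_r)\mathsf P\,d\theta.$$
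So, up to a Lorentz transformation and an error $\mathcal O_8(\epsilon r^{-10})$, the differential $d\Phi$ equals $(dt,(I+tk_0)e)$. That is, $\Phi^*\eta=\bar g+\mathcal O_8(\epsilon r^{-10})$.

For $|\theta|\le4\pi$, $r\ge1$ and $|t|\lesssim r$, both maps differ from the polar coordinate map by $\mathcal O_9(\epsilon r)$. The inverse function theorem at scale $r$ gives a unique branch of $\Phi_0^{-1}\circ\Phi$ of the form $\mathrm{id}+\mathcal O_9(\epsilon r)$. It is single valued, because increasing the angle by $2\pi$ multiplies both maps on the left by $\mathsf H(2\pi)$.

Multiply its difference from the identity by $\chi_0$, and by a cutoff that vanishes for $r\le1$ and equals $1$ for $r\ge2$. The resulting map has differential $I+O(\epsilon)$, so it is a diffeomorphism. A sufficiently close smooth approximation in the Whitney $C^9$ topology, unchanged for $r\le\frac12$, is the required $\Psi$. ∎

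The next lemma shows that $g_Y$ is close to $\eta$ even in strongly boosted frames.

**Lemma 5.** *Let $\mathbf x_0$ have primed coordinates $(t_0,r_0,\theta_0)$. Let $\ell\ge1$ and $\lambda\ge\frac12$ satisfy*
$$r_0\approx\ell\lambda,\qquad|r_0-t_0|\lesssim\ell/\lambda.$$
*Let $L$ be the boost of rapidity $\log\lambda$ in the direction $\theta_0$. Define coordinates $\hat{\mathbf x}$ by $\mathbf x'=\mathbf x_0+\ell L\hat{\mathbf x}$.*

*Suppose that $n\le6$, $\epsilon'\ge\epsilon$, and $|\partial^{\le n}(g'-g_Y)|\lesssim\epsilon'r_0^{-10}$ at $\mathbf x_0$. Then, in the coordinates $\hat{\mathbf x}$, the derivatives of $\ell^{-2}g'-\eta$ of order at most $n$ are $O(\epsilon')$ at $\hat{\mathbf x}=0$.*

*Proof.* We have $|L|\lesssim\lambda\lesssim r_0$. So $g'-g_Y$ contributes at most $\lambda^2(\ell\lambda)^6\epsilon'r_0^{-10}\lesssim\epsilon'$.

For $g_Y$, rotate so that $\theta_0=0$, and write $Y\mathbf x'=Y^{\rm lin}\mathbf x'+Y^{\rm tr}$. Then $\ell^{-1}L^{-1}\Xi=d\hat{\mathbf x}+\hat Y\,d\theta'$, where
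$$\hat Y=(L^{-1}Y^{\rm lin}L)\big(\hat{\mathbf x}+\ell^{-1}L^{-1}\mathbf x_0\big)+\ell^{-1}L^{-1}Y^{\rm tr}.$$
The adjoint action of $L$ on $\mathfrak{so}(1,2)$ has eigenvalues $\lambda,1,\lambda^{-1}$, with fixed eigenvectors. Also
$$|L^{-1}\mathbf x_0|\lesssim\lambda^{-1}|r_0+t_0|+\lambda|r_0-t_0|\lesssim\ell.$$

Next, $\tan\theta'=\ell\hat x^2/(r_0+l(\hat{\mathbf x}))$, where $l$ is a linear form of size $O(r_0)$. So all derivatives of $\theta'$ at $0$ are $O(\ell/r_0)=O(\lambda^{-1})$. It follows that $\hat Y$ and its derivatives are $O(\epsilon^2\lambda)$. Hence $\hat Y\,d\theta'$ and its derivatives are $O(\epsilon^2)$. ∎

### 4.2 The exterior solution

Define
$$\Sigma=\{t'=\Theta(r')\},\qquad\mathcal D=\{t\ge0,\ t'\le\Theta(r')\}.$$
The function $t'-\Theta(r')$ is negative at $t=0$, and its $t$-derivative is $1+O(\epsilon)$. So $\mathcal D$ is a union of vertical segments from $\Sigma_0$ to $\Sigma$.

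**Proposition 6.** *If $M$ is large and $\epsilon$ is small, (1.2) has a smooth solution $g=-dt^2+\gamma$ on a neighbourhood of $\mathcal D$ in $\{t\ge0\}$. It satisfies*
$$|\partial_{t,x}^{\le6}(\gamma-\bar\gamma,\phi)|\lesssim\epsilon\langle x\rangle^{-10}. \tag{4.1}$$
*There is also a proper function $w\ge1$ on $\mathcal D$ that is nonincreasing along future causal curves.*

*Proof.* **A modified system.** Regard $k$ as a tensor with lower indices, and put
$$Z=(\gamma-\bar\gamma,\ k-\bar k,\ \phi,\ p,\ q),\qquad\mathbf b=(\bar\gamma-\gamma_E,\ \bar k).$$
With the Euclidean reference metric, (2.3) reads
$$\partial_tZ=\mathsf A^i(\gamma)\partial_iZ+\mathsf B_0Z+\mathsf B_1(\mathbf b)Z+\mathsf B_2(\mathbf b,Z)Z.$$
Here:

* $\mathsf B_0Z=\big(2(k-\bar k),\,0,\,p,\,(0,-m^2v),\,0\big)$;
* $\mathsf B_1Z$ consists of terms $O(\bar k)\cdot(k-\bar k,p,q)$ and $O(\bar k^2)\cdot(\gamma-\bar\gamma)$;
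* $\mathsf B_2(\mathbf b,0)=0$.

Let $\chi$ be a smooth function of $t'-\Theta(r')$ that equals $1$ when this argument is at most $\frac14$ and $0$ when it is at least $\frac12$. Its derivatives of order at most $9$ are bounded, and $t\le2\langle x\rangle$ on its support.

In the *coefficients* of the system, replace $\mathbf b$ by $\chi_0\mathbf b$, replace $Z$ by $\chi Z$, and replace $\gamma$ by
$$\tilde\gamma=\gamma_E+\chi_0(\bar\gamma-\gamma_E)+\chi(\gamma-\bar\gamma).$$
The result is a symmetric hyperbolic system on all of $\{t\ge0\}$, which agrees with (2.3) near $\mathcal D$. We solve it under the bootstrap assumption
$$|\partial_x^{\le6}Z|\le\sqrt\epsilon\,\langle x\rangle^{-10}\quad\text{on }\operatorname{supp}\chi. \tag{4.2}$$

**The weight.** Put
$$b=a/6,\qquad\zeta=(r'-t')(r'+t')^{-b},\qquad w=\max\{1,\zeta/10\}^N,$$
with $N$ to be chosen. Note that $r'+t'\ge r'/2$ for $t\ge0$.

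The weight is locally Lipschitz and is comparable to a constant on each unit ball. It satisfies $w\lesssim\langle x\rangle^N$. By (3.1), and since $a/(2+a)\ge2b$,
$$w\gtrsim\langle x\rangle^{bN}\quad\text{on }\operatorname{supp}\chi. \tag{4.3}$$

At a point where $\zeta\ge10$, apply Lemma 5 to $\tilde g=-dt^2+\tilde\gamma$, with
$$\ell^2=r'^2-t'^2,\qquad\lambda^2=\frac{r'+t'}{r'-t'}.$$
Lemma 4 and (4.2) give $\ell^{-2}\tilde g=\eta+O(\sqrt\epsilon)$ in the coordinates $\hat{\mathbf x}$. With $\hat x^1$ the radial direction, at that point
$$d\log\zeta=(1-b)\,d\hat x^1-(1+b)\,d\hat t.$$
This covector is $\tilde g$-timelike for small $\epsilon$, and $\partial_t\zeta<0$. Hence
$$\partial_tw+|d_xw|_{\tilde\gamma}\le0\quad\text{almost everywhere}. \tag{4.4}$$

**The energy.** Let $\mathcal E$ be the sum over $|\alpha|\le8$ of the quadratic form
$$\frac{|\gamma-\bar\gamma|^2+|u|^2}{(1+t)^2}+|k-\bar k|^2+\mu_{\tilde\gamma}\big(|p|^2+|mv|^2\big)+\tilde A^{-1}(q,q),$$
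evaluated on $\partial_x^\alpha Z$. Here $\tilde A=\mu_{\tilde\gamma}\tilde\gamma^{-1}$. We differentiate $\int w^2\mathcal E\,dx$.

The mass terms cancel. The terms where a derivative falls on $w$ have a good sign, by (4.4) and the analogue of (3.8). The remaining linear terms are $O((1+t)^{-1})\mathcal E$. This follows from the form of $\mathsf B_0$ and $\mathsf B_1$, and from $1+t\lesssim\langle x\rangle$ on $\operatorname{supp}\chi_0$.

Every nonlinear term in the differentiated equation is supported in $\operatorname{supp}\chi$. At most one of its factors has more than four derivatives on $Z$. By (4.2), the nonlinear errors are therefore bounded by $C\sqrt\epsilon\langle x\rangle^{-10}|\partial_x^{\le8}Z|$. They also contribute $O((1+t)^{-1})\mathcal E$, as does $\partial_t\tilde\gamma$. Thus
$$\frac d{dt}\int w^2\mathcal E\,dx\le\frac{2C_1}{1+t}\int w^2\mathcal E\,dx,$$
where **$C_1$ is independent of $N$**.

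Choose $N$ with $bN\ge C_1+10$, and then $M\ge N+2$. The initial energy is $O(\epsilon^2)$, so Sobolev embedding gives
$$|\partial_x^{\le6}Z|\lesssim\epsilon(1+t)^{C_1}w^{-1}.$$
By (4.3), this is $O(\epsilon\langle x\rangle^{-10})$ on $\operatorname{supp}\chi$, which improves (4.2). Hence the modified system has a global solution.

The equations give the time derivatives in (4.1). The argument of Lemma 2 applies along vertical segments and gives (1.2) near $\mathcal D$. The claims about $w$ follow from (4.3) and (4.4). ∎

### 4.3 The data on $\Sigma$

Identify $\Sigma$ with $\Sigma_*$ through $\Psi$, and hence with $\mathbb H$. We show that the induced data satisfy (3.2), with $C\epsilon$ in place of $\epsilon$.

On a fixed compact part of $\Sigma$, we have $g=\eta+O(\epsilon)$ in $C^6$ in the primed coordinates, and the claim is immediate.

At a point with large $\rho$, take $\ell=R$ and $\lambda=e^\rho$. By (3.1), Lemma 4 and (4.1), Lemma 5 applies with $n=6$. So the $6$-jet of $\ell^{-2}g-\eta$ in the coordinates $\hat{\mathbf x}$ is $O(\epsilon)$.

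In these coordinates the parametrization of $\Sigma_*$ has differential $\ell^{-1}L^{-1}B$, and its Minkowski normal at the base point is $(1,0,0)$. By §3.1, it is a uniformly smooth, uniformly spacelike immersion near that point. The first and second fundamental forms depend smoothly on the $1$-jet of the ambient metric. Hence $\Sigma$ is spacelike for $g$, and the first two terms of (3.2) are $O(\epsilon)$.

Each $\hat{\mathbf x}$-derivative costs at most a factor $Cr$. So (4.1) gives
$$|D^{\le6}\phi|+|D^{\le5}(R\,\partial_\tau\phi)|\lesssim\epsilon r^{-4},$$
where $\partial_\tau$ is the unit normal. Since $R\lesssim r$ and $r\gtrsim e^{2\rho}$, the last two terms of (3.2) are also $O(\epsilon)$.

## 5. Proof of Theorem 1

### 5.1 Existence, completeness and decay

Apply Proposition 3 to the data on $\Sigma$. These data satisfy the constraints, so the solution solves (1.2) by Lemma 2. By uniqueness for (2.3) in normal coordinates from $\Sigma$, it joins smoothly to the solution on $\mathcal D$.

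Repeat the construction for $(\gamma_0,-k_0,\phi_0,-\phi_1)$ and reverse time. The two halves join smoothly along $\Sigma_0$, because (2.3) determines all time derivatives there.

A future causal curve crosses each of the three spacelike interfaces only in the future direction. A causal curve contained in $\mathcal D$ has endpoints in both directions. Towards the past, this holds because $t\ge0$ and its speed is bounded. Towards the future, it holds because $w$ confines the curve to a compact set.

In $[0,\infty)\times\mathbb H$ we have $\gamma\gtrsim h_*$, so a causal curve on which $\tau$ is bounded also has endpoints. Therefore every inextendible causal curve crosses each interface exactly once, and $\tau\to\infty$ at both of its ends. In particular, $\Sigma_0$ and $\Sigma$ are Cauchy surfaces.

Along an affinely parametrized geodesic $(\tau,y)$,
$$\tau''=-k(y',y')\le0.$$
So $\tau$ grows at most linearly, and $\tau\to\infty$ forces the affine parameter to be unbounded. The spacetime is thus causally geodesically complete. It is consequently inextendible, so it is the maximal development. This proves (a).

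In three dimensions, $\mathrm{Riem}$ is a linear function of $T$. Hence (b) follows from Propositions 3 and 6.

### 5.2 Asymptotics

Proposition 3 gives (1.4). Multiply the constraint $K(\gamma)+\det k=T_{00}$ by $\tau^2$ and let $\tau\to\infty$. We have
$$\tau^2K(\gamma)\to K(h_\infty),\qquad\tau k\to I,\qquad\tau^2T_{00}\to\tfrac12|c^\infty|^2.$$
This proves (1.5), and hence (c).

Under the hypotheses of (d), $v$ solves $\Box_gv=m^2v$. Suppose that $c^\infty=0$. Integrating (3.16) from infinity gives
$$|W_0|+|W_1|\lesssim\epsilon s^{-1+4\delta}.$$
Since $s\ge\cosh\rho$ and $2-10\delta>1$, dominated convergence shows that $\|s^\delta(W_0,W_1)\|_{L^2}\to0$.

Let $v'$ solve the same linear equation with smooth, compactly supported data on $\Sigma$, and form $W'$ from it. The $j=0$ estimate of §3.3, applied to $W'$ alone, shows that $\|s^{-\delta}W'\|_{L^2}$ is bounded. The symplectic pairing
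$$\int(v\cdot\partial_\tau v'-v'\cdot\partial_\tau v)\,d\mathrm{vol}_\gamma=\int(W_0\cdot W_1'-W_0'\cdot W_1)\,\mu\,d\mathrm{vol}_{h_*}$$
is conserved and tends to $0$. It therefore vanishes for every such $v'$. So $v$ has zero Cauchy data on $\Sigma$, and $v\equiv0$. The converse is trivial. ∎

### 5.3 Existence of admissible data

Take any smooth matter data that vanish on the unit disc and satisfy the last line of (1.3) for $|\alpha|\le12$. After a translation, this includes all sufficiently small compactly supported data.

Seek $\gamma_0=dr^2+f^2d\theta^2$, with $k_{11}=0$ in the frame $(\partial_r,f^{-1}\partial_\theta)$. The constraints become
$$\partial_r^2f=-(T_{00}+k_{12}^2)f,\qquad\partial_r(f^2k_{12})=f\langle\phi_1,\partial_\theta\phi_0\rangle,$$
$$\partial_r(fk_{22})=\partial_\theta k_{12}-f\langle\phi_1,\partial_r\phi_0\rangle.$$

Start from $f=r$ and $k_0=0$ on the unit disc. For each $\theta$, the first two equations form a system of ODEs, and the third is then an integration. Gronwall's inequality, applied also to the differentiated equations, gives
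$$f=r\big(1+\mathcal O_{10}(\epsilon^2)\big),\qquad k_{12}=\mathcal O_{10}(\epsilon^2r^{-2}),\qquad k_{22}=\mathcal O_{10}(\epsilon^2r^{-1}).$$
Thus (1.3) holds with $\nu=1$.
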